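# Optimal online portfolio selection in nearly quadratic time per round

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm for Cover's online portfolio problem with $d$ assets and $T$ rounds. Its regret is $O(d\log(2+T/d))$, the minimax order, with no assumption on the market. It uses $O(d^2\log(T+d))$ amortized arithmetic operations per round, and memory polynomial in $d$ and $\log T$. Previously, optimal regret cost $\tilde O(d^2T)$ operations per round, and algorithms with cost polylogarithmic in $T$ guaranteed regret at best $O(d^2\log^2T)$. The same method gives a deterministic cutting-plane algorithm with the optimal number of oracle calls and $O(d^2)$ amortized operations per call.

## 1. Introduction

Let $d\ge2$ and let $\Delta$ be the probability simplex in $\mathbb R^d$. In round $t$ the learner chooses $x_t\in\Delta$. An adversary then reveals a nonzero vector of returns $a_t\in\mathbb R^d_+$. The regret is
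$$\max_{u\in\Delta}\sum_{t=1}^T\ln\langle a_t,u\rangle-\sum_{t=1}^T\ln\langle a_t,x_t\rangle .$$
Cover [2] achieved regret $O(d\log T)$ in 1991. For $T>4d$, every algorithm has worst-case regret $\Omega(d\log(1+T/d))$ ([3]; see also [12, Theorem 4]).

Whether optimal regret can be attained by a fast algorithm is a long-standing problem, highlighted at COLT 2020 [8]. The candidate proposed there, follow-the-regularized-leader with a logarithmic barrier, was later shown to fail [9].

### Previous results

The table follows [11]. It assumes $T\ge d$ and omits logarithmic factors from running times.

| Algorithm | Regret | Time per round |
|---|---|---|
| Universal portfolios [2, 4] | $d\log T$ | $d^4T^{14}$ |
| Soft-Bayes [6] | $\sqrt{dT\log d}$ | $d$ |
| Ada-BARRONS [7] | $d^2\log^4T$ | $d^{2.5}T$ |
| BISONS [9] | $d^2\log^2T$ | $\mathrm{poly}(d)$ |
| AdaMix+DONS [10] | $d^2\log^5T$ | $d^3$ |
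| VB-FTRL [11] | $d\log T$ | $d^2T$ |
| **This paper** | $d\log T$ | $d^2$ (amortized) |

A September 2026 account [12] still lists VB-FTRL and AdaMix+DONS as Pareto-optimal. The regret bound of Online Newton Step [5] is proportional to a bound on the gradients, which can be unbounded here. Jézéquel, Ostrovskii and Gaillard [11] suggest that $O(d^2)$ per round, the cost of least squares, is the best one could hope for with optimal regret. We reach it up to one logarithm.

### New results

We count exact arithmetic operations, comparisons and square roots. Memory is the number of stored reals.

**Theorem 1.** Given $d$ and $T$, there is a deterministic algorithm whose regret on every market is at most
$$1604\,d\ln(1600+T/d).$$
For every $t\le T$, its first $t$ rounds take $O(t\,d^2\log(T+d))$ operations. It uses $O(d^3\log^2(T+d))$ memory, and no single round takes more than $O(d^4\log^3(T+d))$ operations.

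If $T$ is unknown, restarting with horizons $2^{2^k}d$, $k=0,1,\dots$, changes only the constants.

Theorem 1 also gives regret $O(\alpha^{-1}d\log(2+T/d))$ for arbitrary differentiable $\alpha$-exp-concave losses $f_t$ on $\Delta$, with no gradient bound. Define $a_t$ by $\langle a_t,u\rangle=1+\alpha\langle\nabla f_t(x_t),x_t-u\rangle$ for $u\in\Delta$. Then $\langle a_t,x_t\rangle=1$, and concavity of $e^{-\alpha f_t}$ gives $\langle a_t,u\rangle\ge e^{\alpha(f_t(x_t)-f_t(u))}$.

**Theorem 2.** Let $P\subseteq[-1,1]^d$ be a convex set given by a separation oracle, and let $0<\varepsilon\le1/2$. A deterministic algorithm finds a point of $P$ or correctly concludes that $\operatorname{vol}P<\varepsilon^d$. It uses $O(d\log(1/\varepsilon))$ oracle calls, $O(d^3\log(1/\varepsilon))$ operations and $O(d^2)$ memory. It does not use fast matrix multiplication.

To my knowledge, the best previous deterministic method with optimal oracle complexity is Vaidya's [13]. It costs $O(d^\omega)$ per call, where $\omega$ is the matrix multiplication exponent; a recent preprint [16] gives $\omega\le9/4$. Lee, Sidford and Wong [14] obtained $\tilde O(d^2)$ per call, and Jiang, Lee, Song and Wong [15] obtained $O(d^2)$. Both use randomization and fast matrix multiplication.

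### The idea and related work

Becker and Fadili [1] compute proximity operators in a diagonal-plus-rank-one metric by dualizing the low-rank coupling. For separable piecewise-linear terms, every coordinate becomes a piecewise affine function of one multiplier. The problem is then solved exactly by locating breakpoints.

Our method has a similar structure across time. Each past round has a scalar variable $z_i$. These variables minimize a separable quadratic under a coupling of rank $d-1$. They are therefore affine functions of one low-dimensional multiplier, and that multiplier is the portfolio. We follow the variables from breakpoint to breakpoint. At each breakpoint we *reset* one term, which is a rank-one change of the metric.

A reset can shrink the metric, so the usual log-determinant argument fails. The main new step, Lemma 6, applies that argument only to the terms that are never reset. Every other term pays for itself, because resetting it releases more potential than inserting it cost.

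Several ingredients are borrowed. Quadratic surrogates come from [5]. Logarithmic barriers and restarts on negative regret come from [7, 9]. Moving along a segment to the first breakpoint is as in Wolfe's algorithm [17], and lazily updated reference slacks appear in [18]. All proofs below are self-contained.

## 2. A quadratic model and its dual

Fix
$$M=1600,\qquad W=Md+T,\qquad \ell=\ln(W/d),\qquad R=(M+4)d\ell .$$
The regret bound in Theorem 1 is $R$.

The algorithm runs in epochs, each starting from scratch. Within an epoch it has a list of *rows*. Row $i$ has a nonzero vector $a_i\ge0$, a weight $\mu_i$, an *anchor* $w_i>0$ and a real variable $z_i$.

- There are $d$ *barrier rows*, whose vectors are the unit vectors $e_j$ and whose weights are $M$. Initially $w_j=1/d$ and $z_j=1$.
- Each round adds a *market row*, with that round's return vector and weight $1$.

Let $\Pi=\{u:\langle\mathbf 1,u\rangle=1\}$, and write $u[j]$ for the $j$th coordinate of $u$. Put
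$$b_i=a_i/w_i,\qquad r_i(u)=\langle b_i,u\rangle-1,\qquad A=\sum_i\mu_ib_ib_i^\top,\qquad q=\sum_i\mu_ib_i .$$
The barrier rows make $A$ positive definite. Also,
$$0\le\mu_ib_i^\top A^{-1}b_i\le1,\qquad\sum_i\mu_ib_i^\top A^{-1}b_i=d.\tag{1}$$

The regularized log-wealth and its quadratic model are
$$L(u)=\sum_i\mu_i\ln\langle a_i,u\rangle,\qquad Q(u)=\sum_i\mu_i\Big(\ln w_i+r_i(u)-\tfrac18r_i(u)^2\Big).$$
Let $x$ be the maximizer of $Q$ on $\Pi$, and put
$$z_i^*=1-\tfrac14r_i(x).$$
Since $\nabla Q(u)=(5q-Au)/4$, we have $x=A^{-1}(5q+\nu\mathbf 1)$, with the scalar $\nu$ determined by $x\in\Pi$. Given $A^{-1}$ and $q$, computing $x$ takes $O(d^2)$ operations.

Call $z$ *balanced* if $\sum_i\mu_iz_ib_i$ is a multiple of $\mathbf 1$. The optimality condition for $x$ says that $z^*$ is balanced. For balanced $z$, the *potential*
$$\Phi=\sum_i\mu_i\Big(\ln w_i+z_ir_i(u)+2(1-z_i)^2\Big)$$
does not depend on $u\in\Pi$. Taking $u=x$ and completing the square gives
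$$\Phi=Q(x)+2\sum_i\mu_i(z_i-z_i^*)^2.\tag{2}$$
At the start of an epoch, $x=\mathbf 1/d$, $z=z^*$ and $\Phi=\Phi_0:=-Md\ln d$.

We use two elementary inequalities:
$$h(z):=z-1-\ln z\le(1-z)^2\quad(z\ge\tfrac12),\qquad \ln(1+r)\le r-\tfrac14r^2\quad(-1<r\le1).\tag{3}$$
In each case the right side minus the left side vanishes at $z=1$ or $r=0$. Its derivative is $(z-1)(2-1/z)$ or $r(1-r)/(2+2r)$, respectively, which proves (3).

Put $D=\sum_i\mu_i(1-z_i)^2$.

**Lemma 3 (certificate).** Let $z$ be balanced and let $u\in\Delta$ have positive coordinates. Suppose each row satisfies $z_i\ge1/2$ or $r_i(u)\le1$. Then $L(u)\le\Phi-D$.

*Proof.* It suffices to show $\ln(1+r)\le zr+(1-z)^2$ for each row. If $z\ge1/2$, the inequality $\ln(z(1+r))\le z(1+r)-1$ gives $\ln(1+r)\le zr+h(z)$, and (3) applies. If $r\le1$, use (3) and the identity $zr+(1-z)^2=r-r^2/4+(1-z-r/2)^2$. ∎

**Resets.** To *reset* a row with $z_i\ge1/2$, replace $(w_i,z_i)$ by $(w_i/z_i,1)$. The product $z_ib_i$ is unchanged, so $z$ stays balanced. By substitution and (3), the change in $\Phi$ is
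$$\mu_i\big(h(z_i)-2(1-z_i)^2\big)\le-\mu_i(1-z_i)^2.\tag{4}$$
Let $K$ be the sum of the amounts $\mu_i(1-z_i)^2$ over all resets so far in the epoch. Call $C=K+D$ the *credit*.

## 3. The algorithm and its regret

A row is either *active* or *frozen*. Rows start active, barrier rows stay active, and frozen rows are never reset. Freezing serves only to save memory, and the monitor in step 2 serves only to save time. For the regret bound alone, one may keep all rows active and inspect all of them in every round.

**One round.**

1. Play $x$ and observe $a$. Insert a market row with anchor $w=\langle a,x\rangle$. Recompute $x$ and set $z\leftarrow z^*$.
2. If the monitor of §4.2 finds an active row with $|z_i-1|\ge1/10$, call Repair.
3. If $C\ge2R$, start a new epoch. Otherwise apply the freezing rule of §4.1.

**Repair.** Repeat the following two steps.

- (a) Reset, one at a time, every active row with $|z_i-1|\ge1/10$.
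- (b) Recompute $x$ and $z^*$. If $|z_i^*-1|<1/10$ for all active rows, set $z\leftarrow z^*$ and stop. Otherwise move $z$ along the segment towards $z^*$, up to the first point where an active row has $|z_i-1|=1/10$.

The vector $z$ is always balanced. Call the state *settled* if $z=z^*$ and $|z_i-1|\le1/8$ for all rows, frozen ones included. In a settled state $|r_i(x)|\le1/2$. In particular $x[j]\ge w_j/2>0$ for each barrier row $j$, so $x$ is a valid portfolio.

The initial state is settled. Section 4 proves by induction that step 2 always ends in a settled state. That induction uses only the next two lemmas, which concern a round that starts settled.

**Lemma 4 (insertion).** Let $x$ be the portfolio played and $b=a/\langle a,x\rangle$. Put $A_+=A+bb^\top$ and $\sigma=b^\top A_+^{-1}b$. Then $\sigma\le1/400$, and step 1 increases $\Phi$ by at most $\ln\langle a,x\rangle+2\sigma$. Regarding the new row as starting from $z_i=1$, step 1 changes each $z_i$ by at most
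$$\sqrt{\sigma\cdot b_i^\top A_+^{-1}b_i}\le1/20 .$$

*Proof.* The barrier rows give $A\succeq M\operatorname{diag}(w_j^{-2})$, and $w_j\le2x[j]$. Since $b\ge0$ and $\langle b,x\rangle=1$,
$$\sigma\le\frac4M\sum_jb[j]^2x[j]^2\le\frac4M=\frac1{400}.$$
For $v\perp\mathbf 1$, the new model satisfies
$$Q_+(x+v)=Q(x)+\ln\langle a,x\rangle+\langle b,v\rangle-\tfrac18\|v\|_{A_+}^2 .$$
At the maximizing $v$ we have $\langle b,v\rangle=\frac14\|v\|_{A_+}^2$. Cauchy–Schwarz gives $\|v\|_{A_+}\le4\sqrt\sigma$, so the last two terms sum to $\frac18\|v\|_{A_+}^2\le2\sigma$. By (2), this bounds the increase of $\Phi$. Each $z_i$ changes by $-\langle b_i,v\rangle/4$, and the last claim follows from Cauchy–Schwarz and (1). ∎

Since $1/8+1/20<1/4$, every active row has $z_i\in[3/4,5/4]$ throughout the round. So (4) applies to every reset.

**Lemma 5 (repair).** Repair terminates and never increases $\Phi+K$. From the end of step 1 through step 2, $C\le32R+1$.

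*Proof.* Monotonicity of $\Phi+K$ follows from (2) and (4).

Let $x$ be the portfolio played, and mark values before the insertion with a minus sign. The first inequality in (3) gives $r\le\ln(1+r)+r^2$ for $r\ge-1/2$. Hence
$$\Phi^-=Q^-(x)\le L^-(x)+\sum_i\mu_ir_i^-(x)^2=L^-(x)+16D^- .$$
By Lemma 4 and monotonicity, at every moment from the end of step 1 through step 2,
$$\Phi+K\le L(x)+16D^-+K^-+1 .$$
Lemma 3 applies with $u=x$: active rows have $z_i\ge3/4$, and frozen rows still have $r_i(x)\le1/2$. Therefore $C\le16C^-+1\le32R+1$, because step 3 ensures $C^-<2R$.

Each pass of Repair performs a reset, and each reset adds at least $1/100$ to $K$. So Repair terminates. ∎

For the rest of this section, consider an epoch after step 2 of its $n$th round, with all its rounds having ended settled. Number these rounds $1,\dots,n$. In round $t$, let $x_t$ be the portfolio played, $a_t$ the returns, $A_t$ the matrix just after the insertion, and $\sigma_t$ the quantity in Lemma 4.

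**Lemma 6 (survivors).** $\displaystyle\sum_{t=1}^n\sigma_t\le2d\ell+K/4$.

*Proof.* Let $k$ and $k'$ count the resets of market rows and barrier rows, respectively. Then
$$K\ge k/100+16k'.$$
Let $U$ be the set of rounds whose market row has never been reset. By Lemma 4, the rounds outside $U$ contribute at most $k/400$ to the sum. It therefore suffices to prove
$$\sum_{t\in U}\sigma_t\le2d\ell+k'.$$

*An upper bound on the determinant.* In a settled state, $\sum_i\mu_iz_ib_i=\lambda\mathbf 1$ for some $\lambda$. Taking the inner product with $x$ gives $\lambda\le\frac98\cdot\frac32W$. All $b_i$ are nonnegative and all $z_i\ge7/8$, so $q[j]\le\frac87\lambda\le2W$. In particular $M/w_j\le2W$ for each barrier row. The next inserted vector $b$ thus satisfies
$$0\le b[j]\le1/x[j]\le2/w_j\le W.\tag{5}$$
After the insertion, $q[j]\le3W$. The $j$th diagonal entry of $A$ is at most $q[j]^2$, because all $\mu_i\ge1$. Hadamard's inequality gives $\det A_n\le(9W^2)^d$.

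*A monotone comparison sequence.* Let $\bar w_j$ be the largest anchor that barrier row $j$ has had so far. Define
$$S_0=M\operatorname{diag}(\bar w_j^{-2}),\qquad S_t=S_0+\sum_{s\in U,\ s\le t}b_sb_s^\top,$$
where $b_s$ is the vector inserted in round $s$. A reset multiplies an anchor by at most $4/3$, so
$$\det S_0\ge(Md^2)^d(3/4)^{2k'}.$$
Rows in $U$ never change, so $S_t\preceq A_t$ for all $t$. For $t\in U$, it follows that
$$\sigma_t\le b_t^\top S_t^{-1}b_t=1-\frac{\det S_{t-1}}{\det S_t}\le\ln\frac{\det S_t}{\det S_{t-1}} .$$
Summing and using $\det S_n\le\det A_n$,
$$\sum_{t\in U}\sigma_t\le d\ln\frac{9W^2}{Md^2}+2k'\ln\frac43\le2d\ell+k'.\qquad∎$$

**Proposition 7.** The regret over these $n$ rounds is at most $R-C/2$. Moreover, $C\le n(1+\ln d)$.

*Proof.* Lemmas 3, 4 and 5 give, for every $u\in\Delta$ with positive coordinates,
$$L(u)+C\le\Phi+K\le\Phi_0+\sum_t\ln\langle a_t,x_t\rangle+2\sum_t\sigma_t.\tag{6}$$
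Given any $u\in\Delta$, put $\theta=Md/W$ and $\tilde u=(1-\theta)u+\theta\mathbf 1/d$. We have $-n\ln(1-\theta)\le T\ln(1+Md/T)\le Md$. Also $1+\ln(1/\theta)=1+\ell-\ln M\le\ell$. Hence
$$L(\tilde u)\ge\sum_t\ln\langle a_t,u\rangle-Md+Md\ln(\theta/d)\ge\sum_t\ln\langle a_t,u\rangle+\Phi_0-Md\ell .$$
Apply (6) to $\tilde u$ and use Lemma 6:
$$\sum_t\ln\frac{\langle a_t,u\rangle}{\langle a_t,x_t\rangle}\le Md\ell+4d\ell+\frac K2-C\le R-\frac C2 .$$
For the second claim, take $u=\mathbf 1/d$ in (6), and use $\langle a_t,x_t\rangle\le d\langle a_t,u\rangle$ and $2\sigma_t\le1$. ∎

A completed epoch has $C\ge2R$, so its regret against every $u$ is nonpositive. The last epoch has regret at most $R$. The total regret is therefore at most $R$.

## 4. Implementation

We store $A$, $A^{-1}$, $q$, $K$, $\sum_i\mu_i$ and the active rows. An insertion or reset changes $A$ by rank one, so the Sherman–Morrison formula updates $A^{-1}$ in $O(d^2)$ operations. When $z=z^*$, any one $z_i$ can be computed from $x$ in $O(d)$ operations, and
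$$16D=x^\top Ax-2\langle q,x\rangle+\sum_i\mu_i .$$
The active $z_i$ are stored explicitly only during Repair. Frozen rows are deleted from memory, although their contributions remain in the stored sums. Their variables $z_i$ occur only in the analysis.

### 4.1 Freezing rows

Put
$$\eta=\frac1{5000R},\qquad\Lambda=d\ln(1+TW^2),\qquad N=\lceil\Lambda/\eta\rceil=O(d^2\log^2(T+d)).$$
For a market row let $g_i=b_i-\mathbf 1$, so that $r_i(u)=\langle g_i,u\rangle$ on $\Pi$. For a set $F$ of market rows, put $G_F=I+\sum_{i\in F}g_ig_i^\top$.

**Freezing rule.** Whenever there are $2N$ active market rows that have never been reset, freeze the subset $F$ given by the next lemma.

**Lemma 8.** Among $2N$ such rows, one can find in $O(Nd^2\log(T+d))$ operations a subset $F$ with $|F|\ge N$ and
$$g_i^\top G_F^{-1}g_i\le2\eta\qquad\text{for all }i\in F.\tag{7}$$

*Proof.* We remove outliers in the spirit of [19], and speed up the removal with symmetric rank-one (SR1) updates. Start with all $2N$ rows in $F$ and with $H=G_F^{-1}$. By (5) and Hadamard's inequality, initially $\ln\det G_F\le\Lambda$. Repeat:

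1. Remove from $F$, one at a time, all rows with $g_i^\top Hg_i>\eta$.
2. Put $E=G_F^{-1}-H$. If $E\preceq H$, stop. Otherwise find $y$ with $y^\top Ey>y^\top Hy$, and set $H\leftarrow H+Eyy^\top E/(y^\top Ey)$.

The relation $H\preceq G_F^{-1}\preceq I$ is invariant. Indeed, removals increase $G_F^{-1}$, and $Eyy^\top E/(y^\top Ey)\preceq E$ by Cauchy–Schwarz. On stopping, $G_F^{-1}\preceq2H$, which gives (7).

Each removal multiplies $\det G_F$ by $1-g_i^\top G_F^{-1}g_i<e^{-\eta}$. Since $\det G_F\ge1$, there are at most $N$ removals.

Each update increases $H$ in the semidefinite order and more than doubles $y^\top Hy$, so it at least doubles $\det H$. Since $e^{-\Lambda}\le\det H\le1$, there are $O(\Lambda)$ updates.

Initialization and removals cost $O(Nd^2)$ in total. Each pass costs $O(d^3)$ to invert $G_F$ and to test $H-E$, or find $y$, by symmetric Gaussian elimination. It costs a further $O(Nd)$ to update the numbers $g_i^\top Hg_i$. As $N\ge d^2$, the bound follows. ∎

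### 4.2 The monitor

For each active market row we keep a nondecreasing number $\rho_i\ge b_i^\top A^{-1}b_i$, as follows.

- The row inserted in round $t$ starts with $\rho_i=\sigma_t+1/T$. Later insertions only decrease $A^{-1}$.
- A reset of row $j$ changes $A^{-1}$ by a rank-one matrix $\pm vv^\top$. If the sign is positive, add $\langle b_i,v\rangle^2$ to $\rho_i$ for each active market row $i\ne j$.
- When a market row $j$ is reset, add $1$ to $\rho_j$. This suffices by (1).

By (1), the sum $\sum_{i\ne j}\mu_ib_i^\top A^{-1}b_i$ lies in $[d-1,d]$ both before and after a reset of row $j$. So **each reset increases $\sum_i\rho_i$ by at most 2**.

The *level* of row $i$ is the largest integer $p\ge0$ with $4^{-p}\ge\min(\rho_i,1)$. It is at most $\log_4T$, it never increases, and it satisfies $2^{-p}\le2\sqrt{\rho_i}$. We keep one linked list per level. We also keep a clock for the epoch,
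$$\tau_t=40\sum_{s\le t}\sqrt{\sigma_s}.$$

In round $t$, the monitor computes $z_i$ and tests whether $|z_i-1|\ge1/10$ for:

- all barrier rows and the new market row;
- all active market rows whose level $p$ satisfies $\lfloor\tau_t/2^p\rfloor\ne\lfloor\tau_{t-1}/2^p\rfloor$.

The clock advances by at most $2$ per round, so these floors can be maintained with counters.

**Lemma 9.** Step 2 always ends in a settled state.

*Proof.* We use induction on the round $t$. After step 2, $z=z^*$. The barrier rows satisfy $|z_j-1|<1/10$, because they were inspected or repaired. In particular $x\in\Delta$.

Let $i$ be an active market row. Let $t_0\le t$ be the last round in which $i$ was inspected or Repair ran. After that round, $|z_i-1|<1/10$. No reset occurs in rounds $t_0+1,\dots,t$, so the level $p$ of row $i$ is constant there. The row is not inspected in those rounds, so $\tau_t-\tau_{t_0}<2^p$. By Lemma 4 and (1), $z_i$ has moved by at most
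$$2^{-p}\sum_{t_0<s\le t}\sqrt{\sigma_s}<1/40 .$$
Hence $|z_i-1|<1/10+1/40=1/8$.

Finally, let $i$ be frozen as a member of a set $F$. No row of $F$ has changed since it was frozen. By (7), Cauchy–Schwarz and Lemma 5,
$$r_i(x)^2\le2\eta\,x^\top G_Fx=2\eta\Big(\|x\|^2+\sum_{j\in F}r_j(x)^2\Big)\le2\eta(1+16D)\le\frac{2(17+512R)}{5000R}<\frac14 .$$
So $|z_i-1|\le1/8$ for frozen rows too. ∎

This completes the proof of the regret bound.

### 4.3 Time and memory

Consider the first $n$ rounds of an epoch. By Lemma 5 and Proposition 7, the number of resets is at most
$$100K=O(\min\{R,\ n\log d\}).\tag{8}$$
Lemma 6 gives $\sum_t\sigma_t=O(R)$. Taking for each market row the last value of $\rho_i$, we also get $\sum_i\rho_i=O(R)$.

*Inspections.* Suppose the last level of row $i$ is $p$. After its first round, the row is inspected only in rounds where $\lfloor\tau/2^p\rfloor$ changes, since its earlier levels were at least $p$. So it is inspected at most $1+2\tau_n\sqrt{\rho_i}$ times. By Cauchy–Schwarz, the number of inspections of market rows is at most
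$$n+2\tau_n\sum_i\sqrt{\rho_i}\le n+80\sqrt{n\sum_t\sigma_t}\,\sqrt{n\sum_i\rho_i}=O(nR).$$
Each costs $O(d)$, for a total of $O(nd^2\ell)$.

*Repairs.* A reset or a move costs $O(d(n+d))$, including the updates of the $\rho_i$. Each pass of Repair contains a reset. Use the first bound in (8) when $n\ge d$, and the second when $n<d$. In both cases the total is $O(nd^2\log(T+d))$.

*Freezing.* Each use of Lemma 8 freezes at least $N$ rows, so the total is $O(nd^2\log(T+d))$.

*Other work.* Maintaining levels costs $O(\log(T+d))$ per row over its lifetime. Everything else, including starting an epoch, costs $O(d^2+\log T)$ per round.

Summing over epochs gives the amortized bound.

At any time there are at most $d+2N+O(R)=O(N)$ active rows, so the memory is $O(Nd)$. A single round contains $O(R)$ resets and moves, each costing $O(Nd)$, and at most one use of Lemma 8. It therefore takes $O(d^4\log^3(T+d))$ operations. Theorem 1 is proved. ∎

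## 5. Proof of Theorem 2

This section uses fresh notation. The cube $[-1,1]^d$ lies in a simplex of volume $(2d)^d/d!\le(2e)^d$. It therefore suffices to apply the following proposition $O(\log(1/\varepsilon))$ times. Localizing by simplices goes back to [20].

**Proposition 10.** Given a simplex $\Sigma\supseteq P$, one can find a point of $P$, prove $P$ empty, or find a simplex $\Sigma'\supseteq P$ with $\operatorname{vol}\Sigma'\le4^{-d}\operatorname{vol}\Sigma$. This takes at most $360d$ oracle calls, $O(d^3)$ operations and $O(d^2)$ memory.

*Proof.* A row is now an affine function $f_i(u)=\langle b_i,u\rangle+\beta_i$ that is nonnegative on $P$, together with a target $m_i$ and a variable $z_i>0$. We start with $d+1$ *facet rows*: the barycentric coordinates of $\Sigma$ multiplied by $d/2$, with $m_i=z_i=5$.

Let $B$ have rows $b_i^\top$, and put $A=B^\top B$. We maintain $B^\top z=0$, so $\sum_iz_if_i$ is the constant $s=\langle\beta,z\rangle$. If $P$ is nonempty then $s>0$, since the facet rows have no common zero. Put
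$$\Phi=\|z-m\|^2+2s,$$
which initially equals $5d$. Subject to $B^\top z=0$, this convex function of $z$ is minimized at
$$z^*=m-\beta-Bx,\qquad\text{where }x=A^{-1}B^\top(m-\beta).$$

*Repair* repeats the following two steps.

- (a) If $s\le0$, halt: $P$ is empty. Otherwise reset every row with $z_i\le m_i/2$, by multiplying $f_i$ by $z_i/m_i$ and setting $z_i\leftarrow m_i$.
- (b) If $z_i^*>m_i/2$ for all $i$, set $z\leftarrow z^*$ and return. Otherwise move $z$ towards $z^*$ until some $z_i=m_i/2$.

A reset preserves $z_if_i$ and lowers $\Phi$ by at least $m_i^2/4$. A move does not increase $\Phi$.

Call Repair once, and then do the following $360d$ times.

1. Query $x$, and stop if $x\in P$. Otherwise the oracle gives $b\ne0$ with $\langle b,u-x\rangle\ge0$ on $P$. Scale $b$ so that $b^\top A^{-1}b=1/9$.
2. Add $\delta=-BA^{-1}b$ to $z$. Append the *cut row* $\langle b,u-x\rangle$, with target and variable both equal to $1$.
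3. Call Repair.

*Counting resets.* Step 2 preserves $B^\top z=0$, and $\|\delta\|=1/3$. So all variables stay positive, and a reset multiplies a facet row by at least $(5/2-1/3)/5>1/3$. Since $z=z^*$ before step 2, that step changes $\Phi$ by
$$2\langle\delta,z-m+\beta\rangle+\|\delta\|^2-2\langle b,x\rangle=-2\langle\delta,Bx\rangle+\tfrac19-2\langle b,x\rangle=\tfrac19 .$$
Let $k$ and $k'$ count resets of cut rows and facet rows. At all times,
$$\Phi+(k+25k')/4\le45d .$$
Just after any reset, $\Phi\ge2s>0$. Hence $k+25k'\le180d$. There are thus $O(d)$ insertions, resets and moves, each costing $O(d^2)$ with rank-one updates of $A^{-1}$.

At the end, $2s\le45d$ and all $z_i>1/2$. Consequently
$$\sum_if_i\le45d\quad\text{on }P.\tag{9}$$

*Survivors.* Fix $d$ of the facet rows, and let $B_0$ be the square matrix of their initial gradients. Form $\sum b_ib_i^\top$ over these $d$ rows, using their final gradients. Its determinant is at least $9^{-k'}(\det B_0)^2$.

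Now add $bb^\top$ for each cut row that was never reset, in order of insertion. Rows only shrink, so before each addition the partial sum is at most the matrix $A$ used to scale that cut. Each addition therefore multiplies the determinant by at least $10/9$. The completed sum is at most the final $A$. As $(10/9)^{25}>9$,
$$\det A\ge(\det B_0)^2(10/9)^{360d-k-25k'}\ge(\det B_0)^2(10/9)^{180d}.\tag{10}$$

*Selecting $d$ rows.* There are $n\le362d$ rows. We use greedy deletion, as in [21]. While $p>d$ rows remain, with Gram matrix $G=\sum b_ib_i^\top$, delete one that minimizes $b_i^\top G^{-1}b_i$. These numbers sum to $d$, so $\det G$ is multiplied by at least $1-d/p$. The final set $J$ of $d$ rows satisfies
$$(\det B_J)^2\ge\det A\Big/\binom nd\ge\det A\big/(362e)^d.\tag{11}$$
After $O(d^3)$ initial work, Sherman–Morrison updates $G^{-1}$ and all the numbers $b_i^\top G^{-1}b_i$ in $O(d^2)$ operations per deletion.

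Put
$$\Sigma'=\Big\{u:\ f_i(u)\ge0\ (i\in J),\ \ \sum_{i\in J}f_i(u)\le45d\Big\}.$$
This simplex contains $P$ by (9). By (10) and (11),
$$\frac{\operatorname{vol}\Sigma'}{\operatorname{vol}\Sigma}=\Big(\frac{45d}{d/2}\Big)^d\frac{|\det B_0|}{|\det B_J|}\le\Big(90\sqrt{362e}\,(9/10)^{90}\Big)^d<4^{-d}.\qquad∎$$

## 6. Limitations

The constants have not been optimized. The constant $1604$ in Theorem 1 is much larger than the constant $30$ proved for VB-FTRL [11]. The nearly quadratic running times are amortized. Both theorems count exact real operations, and I do not analyse bit complexity or numerical stability. No lower bound on running time is claimed.
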